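\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Res}{\operatorname{Res}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\title[{}]{Lower bounds for linear forms in small zeta values}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We show that $1,\zeta(2),\zeta(3)$ have a finite measure of linear independence: an integral linear form of large height $H$ in these numbers exceeds $H^{-27}$ in absolute value. The same argument lowers the bound for the irrationality exponent of $\zeta(5)$ from $171$ to $62$. We use Hankel determinants of the type introduced by Fauzan, with a difference equation taking the place of positivity.
\end{abstract}
\maketitle

\section{Introduction}
Let $\zeta(k)=\sum_{j=1}^\infty j^{-k}$ for integers $k\geq2$. The irrationality exponent $\mu(\vartheta)$ of an irrational number $\vartheta$ is the infimum of the $\mu$ such that
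\[
|\vartheta-a/b|>b^{-\mu}
\]
for all integers $a$ and all large integers $b$. Ap\'ery's approximations \cite{A} show that $\mu(\zeta(2))$ and $\mu(\zeta(3))$ are finite. They give no lower bound for a general form
\[
c_0+c_2\zeta(2)+c_3\zeta(3),\qquad c_0,c_2,c_3\in\Z .
\]
Dauguet and Zudilin \cite{DZ} bounded such forms from below when the coefficients have a special arithmetic structure.

Hankel determinants were proposed for questions of this kind by Zudilin \cite{Z} and Brown \cite{B}. Fauzan \cite{F} used them to prove that $\zeta(5)$ is irrational, with $\mu(\zeta(5))\leq260$, and Niedbala Giraudin \cite{N} lowered this bound to $171$. See also \cite{W}. Lai \cite{L} proved that $1,\zeta(3),\zeta(4)$ are linearly independent over $\Q$.

In this note we bound every form in $1,\zeta(2),\zeta(3)$ from below by a fixed power of its height, and we prove that $\mu(\zeta(5))\leq62$. The first result contains the linear independence of $1,\zeta(2),\zeta(3)$. We recall informal announcements of this qualitative statement in the autumn of 2026. We were not able to consult them, and we claim no priority for it. We know of no earlier measure for this triple.

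The general plan is that of \cite{F}. This includes the Bernoulli functional, the weight built from Pochhammer symbols, the treatment of primes by residue classes and the use of logarithmic energy. Our contributions are a non-vanishing statement which holds uniformly in the coefficients, whatever their signs, and estimates in closed form for new choices of the parameters.

\section{Linear forms and Hankel determinants}
\begin{thm}\label{t-1}
There is a constant $H_0$ with the following properties.
\begin{enumerate}
\item[(i)] If $c_0,c_2,c_3\in\Z$ and $H=\max(|c_2|,|c_3|)\geq H_0$, then
\[
|c_0+c_2\zeta(2)+c_3\zeta(3)|>H^{-27}.
\]
\item[(ii)] If $c_0,c_5\in\Z$ and $H=|c_5|\geq H_0$, then
\[
|c_0+c_5\zeta(5)|>H^{-61}.
\]
\end{enumerate}
\end{thm}

A linear relation could be multiplied by a large integer, so (i) implies that $1,\zeta(2),\zeta(3)$ are linearly independent. We also get $\mu(\zeta(3)/\pi^2)\leq28$ and $\mu(\zeta(5))\leq62$. These bounds remain far from the expected value $2$. The theorem is proved in Section \ref{s-6}.

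We treat the two parts together, as cases (i) and (ii). The index $k$ runs over $\{2,3\}$ in case (i) and over $\{5\}$ in case (ii), and $K$ is its largest value. Put $\xi=c_0+\sum_kc_k\zeta(k)$. Let $n$ be a large integer, $(t)_n=t(t+1)\cdots(t+n-1)$, and
\[
w(t)=\frac{(t)_n^{\,\alpha}}{(t)_{Ln}}\,.
\]
The weight $W$ and the parameters are as follows.
\[
\begin{array}{c|c|cccccc}
&W(t)&K&\alpha&L&\epsilon&\nu&h\\ \hline
\text{(i)}&w(t)&3&4&7&1&3&5\\
\text{(ii)}&w(t)w(1-t)&5&5&9&2&8&17
\end{array}
\]
Here $\epsilon$ is the number of factors of $W$ and $\nu=\epsilon(L-\alpha)$, so that $\deg W=-\nu n$. For $m\in\Z$ let $m^*=\max(-m,m-1)$. Then $W$ has zeros of order $\alpha-1$ at the $m$ with $m^*<n$ and simple poles at the $m$ with $n\leq m^*<Ln$. In case (i) only $m\leq0$ occur.

For a rational function $R$ with poles in $\Z$ set
\begin{equation}\label{e-lambda}
\lambda_k(R)=\frac{(-1)^k}{(k-1)!}\,\frac1{2\pi i}
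\int_{1/2-i\infty}^{1/2+i\infty}R^{(k-2)}(t)\,\frac{\pi^2\,dt}{\sin^2\pi t}\,.
\end{equation}
The Fourier transform of $\cosh^{-2}$ gives
\begin{equation}\label{e-gen}
\sum_{j=0}^\infty\lambda_k(t^j)\frac{x^j}{j!}=\frac{(-x)^{k-2}}{(k-1)!}\,\frac{xe^x}{e^x-1}\,.
\end{equation}
Moving the contour to the right, we find $\lambda_k(1/(t+j))=\zeta(k)-S_k(j)$ for $j\geq0$, where $S_k(j)=\sum_{l=1}^jl^{-k}$. If $k$ is odd, the substitution $t\mapsto1-t$ gives the same value for $\lambda_k(1/(t-1-j))$.

Let $\Res R$ denote the sum of the residues of $R$ at its finite poles. On polynomial multiples of $W$, on polynomials, and on the fractions $1/(t-m)$ with $m$ a pole of $W$, we consider
\[
\Lambda(R)=\sum_kc_k\lambda_k(R)-\xi\,\Res R .
\]
For such $m$ we have
\[
\Lambda\Bigl(\frac1{t-m}\Bigr)=\Phi(m),\qquad\text{where}\quad\Phi(m)=-c_0-\sum_kc_kS_k(m^*).
\]
Hence
\[
\Delta_N=\det\bigl(\Lambda(t^{i+j}W)\bigr)_{0\leq i,j<N},\qquad\Delta_0=1,
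\]
is a homogeneous polynomial of degree $N$ in $c_0$ and the $c_k$, with rational coefficients. All error terms below refer to $n\to\infty$ and are independent of $c_0$ and the $c_k$.

\section{A difference equation}
\begin{proposition}\label{p-1}
There is a constant $d$ such that, for every $n$ and all integers $c_0,c_k$ with $H\neq0$, we have $\Delta_N\neq0$ for some $N$ with $hn-d<N\leq hn$.
\end{proposition}

The argument adapts the use of Pearson's equation in the theory of semiclassical orthogonal polynomials.
\medskip

\noindent{\it Proof:}
We have $w(t+1)/w(t)=(t+n)^\alpha t^{1-\alpha}(t+Ln)^{-1}$. So there are monic polynomials $A,B$, of the same degree $d$ independent of $n$, with
\[
B(t+1)W(t+1)=A(t)W(t).
\]
Multiplying both sides by $t^K$, we may assume that $t^K$ divides $A$. For any polynomial $Q$, the function $R=QBW$ then vanishes to order $K$ at $t=1$, and the contour in \eqref{e-lambda} can be shifted by $1$. Since $\Res$ is translation invariant as well,
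\begin{equation}\label{e-shift}
\Lambda(QBW)=\Lambda\bigl(Q(t+1)AW\bigr).
\end{equation}

Let $N\leq hn$ be maximal with $\Delta_N\neq0$. Let $P$ be the monic polynomial of degree $N$ with $\Lambda(t^jPW)=0$ for $j<N$. We claim that
\begin{equation}\label{e-orth}
\Lambda(t^jPW)=0\qquad\text{for all }j<hn .
\end{equation}
Otherwise take the least $j$ for which this fails. In the basis
\[
1,\dots,t^{N-1},\ P,\ tP,\dots,t^{j-N}P
\]
the form $\Lambda(Q_1Q_2W)$ is block diagonal. The first block has determinant $\Delta_N$. The second vanishes above its antidiagonal and is non-zero on it. Thus $\Delta_{j+1}\neq0$, contrary to the choice of $N$.

Suppose now that $N\leq hn-d$. Write $P(t-1)B=PB_1+P_1$ with $\deg P_1<N$, so that $B_1$ is monic of degree $d$. Taking $Q=t^jP(t-1)$ in \eqref{e-shift} and using \eqref{e-orth}, we get $\Lambda(t^jP_1W)=0$ for $j<N$. Hence $P_1=0$. For arbitrary $j\geq0$ the same choice of $Q$ then gives
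\[
\Lambda(T_jPW)=0,\qquad T_j=(t+1)^jA-t^jB_1 .
\]
Here $T_jPW=R(t+1)-R(t)$ with $R=t^jB_1PW$. If $j+d-1\geq hn$, then $\deg R>0$ because $h>\nu$, and so $T_j$ has degree exactly $j+d-1$. Together with \eqref{e-orth}, this shows that $\Lambda(QPW)=0$ for every polynomial $Q$.

In particular $\Lambda$ vanishes on all multiples of a non-zero polynomial $Y$. The series $\sum\Lambda(t^j)x^j/j!$ is then annihilated by $Y(d/dx)$, so it is entire. But by \eqref{e-gen} it has infinitely many poles. This is a contradiction.
\hfill$\square$

\section{Denominators}
In this section $c_0$ and the $c_k$ are indeterminates. For a prime $p$, we extend the $p$-adic valuation $v$ to polynomials by taking the minimum over the coefficients, and then to rational functions.

\begin{proposition}\label{p-2}
Let $hn-d<N\leq hn$. There is a positive rational number $\delta_N$ such that $\delta_N\Delta_N$ has integral coefficients and
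\[
\ln\delta_N\leq-h(h-\nu)n^2\ln n+(D+o(1))n^2,
\]
where $D<66.35$ in case {\rm(i)} and $D<358.28$ in case {\rm(ii)}.
\end{proposition}

\begin{lemma}\label{l-1}
Let $R\in W\cdot\Z[t]$, and let $q=p^e$ with $e\geq1$ and $pq>2Ln$. Suppose that $v(R(r+qz))\geq\omega$ for all $r\in\Z$, where $z$ is an indeterminate.
\begin{enumerate}
\item[(a)] We have $v(\Lambda(R))\geq\omega-(K-1)e-4$.
\item[(b)] If $e=1$, $p>5$ and $\omega\leq p-2$, then $v(\Lambda(R))\geq\omega-K+1$.
\end{enumerate}
\end{lemma}

\noindent{\it Proof:}
For distinct poles $m,m'$ of $W$ we have $v(m-m'+qz)=v(m-m')$. Taking $r=m$, we obtain $v(\Res_mR)\geq\omega+e$. Since $v(\Phi(m))\geq-Ke$, the polar terms of $R$ satisfy both bounds.

Each polar term also satisfies the hypothesis on the valuations made for $R$. Hence so does the polynomial part $f\in\Z[t]$ of $R$. By \eqref{e-gen},
\[
\lambda_k(f)=q^{1-k}\sum_{r=0}^{q-1}\lambda_k\bigl(f(qt-r)\bigr).
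\]
The von Staudt--Clausen theorem gives $v(\lambda_k(t^j))\geq-1-v(24)$, and (a) follows. In the situation of (b), $\lambda_k(t^j)$ is $p$-integral for $j<p-1$. For $j\geq p-1$ the coefficient of $t^j$ in $f(pt-r)$ has valuation at least $p-1\geq\omega+1$. This proves (b).
\hfill$\square$
\medskip

\noindent{\it Proof of Proposition \ref{p-2}:}
We have to bound $-\sum_pv(\Delta_N)\ln p$. Write $p=xn$, and let $x_0=7/3$ in case (i) and $x_0=4$ in case (ii). For a residue class $r$ modulo $p$, let $\nu_r$ be the number of poles minus the number of zeros of $W$ in this class, counted with multiplicity. Thus $\sum_r\nu_r=\nu n$.

\medskip\noindent{\bf The primes $p\leq n^{2/3}$.}
Let $q=p^e$ be the least power of $p$ exceeding $20n$. After the substitution $t=r+qz$, a product of $l\leq20n$ consecutive factors $t-m$ has valuation $l/(p-1)+O(e)$. We compute $\Delta_N$ in the basis $(t)_j$, $0\leq j<N$. Lemma \ref{l-1}(a) gives
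\begin{equation}\label{e-small}
-v(\Delta_N)\leq-\frac{N(N-\nu n)}{p-1}+O(ne).
\end{equation}
The error terms, weighted by $\ln p$, add up to $O(n^{5/3})$.

\medskip\noindent{\bf The primes $n^{2/3}<p\leq x_0n$.}
Among the pairs $(r,i)$ with $0\leq r<p$ and $i\geq0$, select $N$ for which $i-\nu_r/2$ is smallest. They are given by conditions $i<n_r$, where $\sum n_r=N$. The polynomials
\[
P_{r,i}=(t-r)^i\prod_{s\neq r}(t-s)^{n_s},\qquad i<n_r,
\]
form a basis over $\Z_p$ of the polynomials of degree less than $N$, by the Chinese remainder theorem.

By the selection, $n_s-\nu_s/2\geq i-\nu_r/2$ for all $s$. So $P_{r,i}P_{r',i'}W$ satisfies the hypothesis of Lemma \ref{l-1}(b) with
\[
\omega=(i-\nu_r/2)+(i'-\nu_{r'}/2)=O(n^{1/3}).
\]
It follows that $-v(\Delta_N)\leq\sum_rn_r(\nu_r+K-n_r)$. Maximizing over real $n_r$ with sum $N$, we get
\begin{equation}\label{e-medium}
-v(\Delta_N)\leq KN-\frac{N(N-\nu n)}p+\frac14\sum_r\Bigl(\nu_r-\frac{\nu n}p\Bigr)^2 .
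\end{equation}

Put $g_l=\{l/x\}(1-\{l/x\})$, where braces denote the fractional part. If we count $ln$ consecutive integers by residue classes, the squared deviations from the mean add up to $pg_l$. By polarization, the last sum in \eqref{e-medium} equals
\[
p\,(12g_1+4g_6-3g_7),\qquad p\,(25g_2+10g_8-10g_{10}+g_{18})
\]
in the two cases. Let $j=\lfloor l/x_0\rfloor$ and let $\gamma$ be Euler's constant. Integrating between consecutive points $l/i$, $i=1,2,\dots$, we find
\begin{multline*}
J_l=\int_0^{x_0}xg_l\,dx
=l^2\Bigl(\ln\frac l{x_0}+\gamma-S_1(j)-\frac32\Bigr)\\
+(2j+1)lx_0-\frac{j(j+1)}2x_0^2 .
\end{multline*}
In case (i), $J_1,J_6,J_7$ are $0.56325$, $0.44705$, $0.44891$. In case (ii), $J_2,J_8,J_{10},J_{18}$ are $1.53627$, $1.30322$, $1.35064$, $1.33895$. One quarter of the corresponding combination is $J=1.8001$ and $J=9.8179$, respectively.

We now use the prime number theorem, together with its consequence $\sum_{p\leq y}\ln p/(p-1)=\ln y-\gamma+o(1)$. By \eqref{e-small} and \eqref{e-medium}, the primes $p\leq x_0n$ contribute at most
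\begin{equation}\label{e-sum}
\bigl(Khx_0-h(h-\nu)(\ln(x_0n)-\gamma)+J+o(1)\bigr)n^2 .
\end{equation}

\medskip\noindent{\bf The primes $p>x_0n$.}
For a matrix $M$, let $\beta(M)\geq0$ be the maximum of $-v$ over all its minors, the empty one included. Expanding the minors of a sum shows that $\beta(M+M')\leq\beta(M)+\beta(M')$. By partial fractions, our Hankel matrix is $M_\infty+\sum_rM_r$. Here $M_\infty$ comes from the polynomial parts, and
\[
(M_r)_{ij}=\sum_{m\equiv r}\Phi(m)\,m^{i+j}\Res_mW .
\]

The matrix $pM_\infty$ is $p$-integral. In case (i), $\Lambda(t^j)$ is $p$-integral for $j<p-1$. In case (ii) this holds for $j<4p-1$. Indeed,
\[
\lambda_5(t^j)=-\tfrac1{24}\,j(j-1)(j-2)B_{j-3}(1),
\]
where $B_l$ is the Bernoulli polynomial, and $p$ divides $j(j-1)(j-2)$ if $j-3=l(p-1)$ with $l=1,2,3$. The polynomial part of $t^{i+j}W$ has degree at most $i+j-\nu n$. Counting the rows that can contain a non-integral entry, we get
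\[
\beta(M_\infty)\leq n(7-x)_+\ \text{ in case (i)},\qquad
\beta(M_\infty)\leq n(26-4x)_+\ \text{ in case (ii)}.
\]

Call a pole $m$ {\em outer} if $m^*\geq p$, and let $\rho_r$ be the number of outer poles in the class $r$. Then $\nu_r\leq\rho_r+2$. We claim that, for $\theta=0,1$,
\begin{equation}\label{e-class}
\beta(p^\theta M_r)\leq\sum_{i=0}^{\rho_r-1}(\nu_r+K-1-\theta-2i)_+ .
\end{equation}
Choose the representative $r$ in $(-p,0]$. Partial fractions over $\Z_p$ show that $\sum_{m\equiv r}m^j\Res_mW$ is $p$-integral. So we may replace $\Phi(m)$ by $\Phi(m)-\Phi(r)$. This difference vanishes at $m=r$ and has valuation at least $-K$ at the outer poles. In case (ii) there remains the point $r+p$. There it has valuation at least $1$, since $S_5(p-1-j)\equiv S_5(j)\pmod p$.

We have $v(\Res_mW)=1-\nu_r$. Every $s\times s$ minor of $(m^j)_{m\equiv r,\,j\geq0}$ is divisible by a Vandermonde determinant, hence by $p^{s(s-1)/2}$. By the Cauchy--Binet formula, a minor of $p^\theta M_r$ is a sum over sets of poles. List the poles of such a set with the outer ones first. The pole in position $i=0,1,\dots$ then contributes to $-v$ at most $\nu_r+K-1-\theta-2i$ if it is outer, and at most $\nu_r-2-\theta-2i$ if it is $r+p$. The second number is smaller than the first, and it is not positive if $i=\rho_r$. This proves \eqref{e-class}.

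We apply these bounds in the inequality
\[
-v(\Delta_N)\leq\theta N+\beta(p^\theta M_\infty)+\sum_r\beta(p^\theta M_r).
\]
For $x>L$ and $\theta=0$ the right-hand side is zero. Let $x_0<x\leq L$. Then $\sum_r\rho_r=\epsilon(L-x)n$. Exactly $\epsilon n$ classes contain a zero of $W$, and we call them {\em special}. We have $\nu_r=\rho_r+\epsilon-\alpha$ for these and $\nu_r=\rho_r+\epsilon$ for the others. Let $Zn$ be the sum of $\rho_r$ over the special classes.

In case (i) we have $\rho_r\leq2$. We take $\theta=0$ for $x\geq4$ and $\theta=1$ otherwise. The bound \eqref{e-class} is then $0$ for special classes and $(4-\theta)\rho_r$ for the others. Hence $-v(\Delta_N)\leq nF(x)$, where $Z$ and $F$ are linear between the following values.
\[
\begin{array}{c|cccccc}
x&7/3&3&7/2&4&6&7\\ \hline
Z&2&2&1&1&1&0\\
F&13&11&25/2&11&1&0
\end{array}
\]

In case (ii) we have $\rho_r\leq3$. We take $\theta=0$ for $x\geq9/2$ and $\theta=1$ otherwise. The bound \eqref{e-class} is $(2-\theta)\rho_r$ for special classes and $(7-\theta)\rho_r$ for the others, with one exception. For $x<9/2$ there are $(18-4x)n$ special classes with $\rho_r=3$, and each gives $4$ instead of $3$. The table is now
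\[
\begin{array}{c|cccccc}
x&4&9/2&5&13/2&8&9\\ \hline
Z&6&4&2&2&2&0\\
F&49&51&52&25&4&0
\end{array}
\]

The integrals of $F$ are $129/4$ and $529/4$. Adding them to \eqref{e-sum}, we obtain in the two cases
\begin{align*}
D&=35-10\bigl(\ln\tfrac73-\gamma\bigr)+J+\tfrac{129}4=66.349\ldots,\\
D&=340-153(\ln4-\gamma)+J+\tfrac{529}4=358.278\ldots
\end{align*}
\hfill$\square$

\section{The size of the determinant}
\begin{proposition}\label{p-3}
Let $hn-d<N\leq hn$. Then
\[
\ln|\Delta_N|\leq N\ln\bigl(H+|\xi|e^{\tau n}\bigr)+h(h-\nu)n^2\ln n-(E-o(1))n^2,
\]
where $\tau=36.5$, $E>73.07$ in case {\rm(i)}, and $\tau=70.1$, $E>376.64$ in case {\rm(ii)}.
\end{proposition}

The proof uses the external field
\[
V(y)=2\pi|y|+\epsilon\int_0^L\ln|u+iy|\,du-\epsilon\alpha\int_0^1\ln|u+iy|\,du .
\]
Following Buyarov and Rakhmanov \cite{BR}, we balance it by a superposition of arcsine measures. For an upper bound it does not matter that our superposition may fail to be positive. Let $s$ run over $\{0,1,L\}$ and put
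\begin{gather*}
\kappa_1=\epsilon\alpha/2,\qquad\kappa_L=-\epsilon/2,\qquad\kappa_0=2-\kappa_1-\kappa_L,\\
\eta(b)=\sum_s\kappa_s\bigl(\sqrt{s^2+b^2}-s\bigr).
\end{gather*}
In both cases $\eta$ is positive and increasing on $[1,\infty)$. Let $a>1$ be the solution of $\eta(a)=h$. Let $\sigma_b$ be the arcsine probability measure on the segment $[-ib,ib]$, and set
\[
\sigma=\int_0^a\sigma_b\,d\eta(b),\qquad U(z)=\int\ln|z-z'|\,d\sigma(z').
\]
Then $\sigma$ is a signed measure of mass $h$, and $U$ is continuous and even.

\begin{lemma}\label{l-2}
Let $\ell=V(0)-2U(0)$ and $E=h\ell+\int U\,d\sigma$.
\begin{enumerate}
\item[(a)] $V(y)-2U(iy)\geq\ell$ for all real $y$, with equality for $|y|\leq a$.
\item[(b)] Every compactly supported positive measure $\chi$ of mass $h$ on $\R$ satisfies
\[
\int V\,d\chi-\iint\ln|y-y'|\,d\chi(y)\,d\chi(y')\geq E .
\]
\end{enumerate}
\end{lemma}

\noindent{\it Proof:}
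For $y>0$ we have
\[
V'(y)=\pi\kappa_0+2\sum_{s>0}\kappa_s\arctan\frac ys=2\int_0^y\frac{d\eta(b)}{\sqrt{y^2-b^2}}\,.
\]
Hence $V(y)=V(0)+2\int_0^y\operatorname{arcosh}(y/b)\,d\eta(b)$. The potential of $\sigma_b$ at $iy$ is $\ln(b/2)$ for $y\leq b$, and $\ln(b/2)+\operatorname{arcosh}(y/b)$ for $y\geq b$. Since $\eta$ increases beyond $a$, this gives (a).

For (b) we may assume that $\chi$ has finite energy, and we move it to the imaginary axis. A compactly supported signed measure of mass zero has non-negative logarithmic energy (\cite{ST}, Lemma I.1.8). Applied to $\chi-\sigma$, this shows that the left-hand side is at least $\int(V-2U)\,d\chi+\int U\,d\sigma$. Now use (a).
\hfill$\square$
\medskip

These quantities are elementary. The mutual potential of $\sigma_b$ and $\sigma_{b'}$ is $\ln(\max(b,b')/2)$, so
\[
\int U\,d\sigma=h^2\ln\frac a2-\int_0^a\eta(b)^2\,\frac{db}b\,.
\]
Put $u_s(b)=(\sqrt{s^2+b^2}-s)/b$, $u_s=u_s(a)$, and
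\[
G_{ss'}=(s+s')^2\ln(1-u_su_{s'})-(s-s')^2\ln(1+u_su_{s'}),\qquad G_{00}=0.
\]
Differentiation with respect to $a$ shows that
\[
2\int_0^ab\,u_s(b)u_{s'}(b)\,db=a^2u_su_{s'}-a(su_{s'}+s'u_s)-G_{ss'} .
\]
In the same way one evaluates $U(x)=\int_0^a\ln\frac12(x+\sqrt{x^2+b^2})\,d\eta(b)$ for $x\geq0$. The results are, with $x>0$ in the last formula,
\begin{align*}
\ell&=(\nu-2h)\Bigl(\ln\frac a2-1\Bigr)+2\sum_s\kappa_ss\ln u_s,\\
E&=h(h-\nu)\Bigl(\frac32-\ln\frac a2\Bigr)+2h\sum_s\kappa_ss\ln u_s+\frac12\sum_{s,s'}\kappa_s\kappa_{s'}G_{ss'},\\
U(x)&=h\ln\frac a{2u_x}-h\\
&\quad-\sum_s\kappa_s\bigl((x+s)\ln(1-u_su_x)-(x-s)\ln(1+u_su_x)\bigr).
\end{align*}
The rounded numerical values are as follows.
\[
\begin{array}{c|rr}
&\text{(i)}&\text{(ii)}\\ \hline
a&2.76504&8.31874\\
u_1&0.70173&0.88699\\
u_L&0.19035&0.39137\\
\sum\kappa_s\kappa_{s'}G_{ss'}&20.680&197.116\\
\ell&14.928&4.627\\
E&73.079&376.653\\
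U(L)&9.803&38.542
\end{array}
\]

The residues of $W$ are governed by the function
\[
\psi(x)=\alpha\int_{I_1}\ln|x-u|\,du-\int_{I_L}\ln|x-u|\,du,
\]
where $I_s=[0,s]$ in case (i) and $I_s=[-s,s]$ in case (ii).

\begin{lemma}\label{l-3}
The function $\varphi=2U+\ell+\psi$ is less than $\tau$ on $[1,L]$.
\end{lemma}

\noindent{\it Proof:}
Integration by parts gives
\[
U'(x)=\frac h{\sqrt{x^2+a^2}}+\int_0^a\frac{b\,\eta(b)\,db}{(x^2+b^2)^{3/2}}\,.
\]
In case (i), $\eta\geq0$. So for $1<x<7$,
\[
\varphi'(x)\geq\frac{10}{7.53}+4\ln\frac x{x-1}-\ln\frac x{7-x}\geq1.94-\ln\frac7{7-x}\,.
\]
Integrating the negative part, we get $\varphi\leq\varphi(7)+7e^{-1.94}$. Here $\psi(7)<0.87$ and $\varphi(7)<35.41$, so $\varphi<36.5$.

In case (ii), $\eta(b)\geq-2b$ on $[0,1]$, so $U'(x)\geq17/12.26-2/(3x^3)$. Also $5\ln\frac{x+1}{x-1}\geq10/x+10/(3x^3)$. Hence
\[
\varphi'(x)=2U'(x)+5\ln\frac{x+1}{x-1}-\ln\frac{9+x}{9-x}\geq3.88-\ln\frac{18}{9-x}\,,
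\]
and $\varphi\leq\varphi(9)+18e^{-3.88}$. Here $\psi(9)<-12.07$ and $\varphi(9)<69.65$, so $\varphi<70.1$.
\hfill$\square$
\medskip

\noindent{\it Proof of Proposition \ref{p-3}:}
For complex polynomials of degree less than $N$ put
\[
\|P\|^2=\int_\R|P(\tfrac12+iny)|^2e^{-nV(y)}\,dy .
\]
Comparing sums of logarithms with integrals, we find
\begin{align*}
|W(\tfrac12+iny)|\,e^{-2\pi n|y|}&\leq n^{-\nu n+O(1)}e^{-nV(y)},\\
|\Res_mW|&\leq n^{-\nu n+O(1)}e^{n\psi(x_m)},
\end{align*}
uniformly in $y$ and in the pole $m$. Here $x_m=|m-\frac12|/n$ lies in $[1,L]$. After integration by parts in \eqref{e-lambda}, the kernel of $\lambda_k$ is $O(e^{-2\pi|\mathrm{Im}\,t|})$. Therefore
\[
|\lambda_k(PQW)|\leq n^{-\nu n+O(1)}\|P\|\,\|Q\| .
\]

Next we bound $P$ at the poles. On an interval $I$, a polynomial $f$ of degree less than $N$ satisfies $\sup|f|^2\leq N^2|I|^{-1}\int_I|f|^2$, as one sees from its Legendre expansion. We use this with $|I|=1/n$. Since $V$ is Lipschitz, Lemma \ref{l-2}(a) gives
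\[
|P(\tfrac12+nz)|^2\leq n^{O(1)}\|P\|^2e^{n(2U(z)+\ell)}
\]
for $z\in[-ia,ia]$. Off this segment, $\ln|P(\frac12+nz)|-nU(z)$ is subharmonic, and it is bounded above at infinity because $\deg P<hn$. So the inequality holds for all $z$. We apply it at the poles and use Lemma \ref{l-3}. This gives
\[
|\Lambda(PQW)|\leq C\,\|P\|\,\|Q\|,\qquad C=n^{-\nu n+O(1)}\bigl(H+|\xi|e^{\tau n}\bigr).
\]

Passing to an orthonormal basis, we see that $|\Delta_N|$ is at most $C^N$ times the Gram determinant of $1,t,\dots,t^{N-1}$. By Heine's formula the latter equals
\[
\frac{n^{N(N-1)}}{N!}\int_{\R^N}\prod_{i<j}(y_i-y_j)^2\prod_ie^{-nV(y_i)}\,dy .
\]
We recall the following standard fact (\cite{AGZ}, Theorem 2.6.1 and its proof). Let $V_0$ be continuous with $V_0(y)/\ln|y|\to\infty$ as $|y|\to\infty$. Then
\begin{multline*}
\lim_{N\to\infty}\frac1{N^2}\ln\int_{\R^N}\prod_{i<j}(y_i-y_j)^2\prod_ie^{-NV_0(y_i)}\,dy\\
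=-\min_\chi\Bigl(\int V_0\,d\chi-\iint\ln|y-y'|\,d\chi\,d\chi\Bigr),
\end{multline*}
where $\chi$ runs over probability measures, and the minimizer has compact support.

We take $V_0=V/h$. Since $0\leq n-N/h<d/h$ and $V$ is bounded below, $e^{-nV}=O(e^{-NV_0})$. By Lemma \ref{l-2}(b), the logarithm of the Gram determinant is at most $h^2n^2\ln n-(E-o(1))n^2$. The proposition follows.
\hfill$\square$

\section{Proof of Theorem \ref{t-1}}\label{s-6}
Let $H$ be large. Put $(h',E')=(5,\,6.7)$ in case (i) and $(h',E')=(16,\,18.3)$ in case (ii), so that $E'<E-D$. Choose
\[
n=\Bigl\lceil\frac{h'}{E'}\ln H\Bigr\rceil,
\]
and take $N$ from Proposition \ref{p-1}. By Proposition \ref{p-2}, $\delta_N\Delta_N$ is a non-zero integer. We claim that
\begin{equation}\label{e-lower}
|\delta_N\Delta_N|\geq H^{N-h'n}.
\end{equation}
In case (i) this is clear, as $N\leq h'n$. In case (ii), $W$ has $16n$ poles, so the coefficient of $c_0$ in the Hankel matrix has rank at most $16n$. The integral homogeneous polynomial $\delta_N\Delta_N$ is therefore divisible by $c_5^{N-16n}$, which gives \eqref{e-lower}.

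Suppose that $|\xi|\leq He^{-\tau n}$. Then \eqref{e-lower} and Propositions \ref{p-2} and \ref{p-3} yield
\[
0\leq h'n\ln H-(E-D-o(1))n^2\leq(E'-E+D+o(1))n^2 .
\]
This is impossible for large $H$. Hence
\[
|\xi|>He^{-\tau n}\geq e^{-\tau}H^{1-\tau h'/E'} .
\]
Finally, $\tau h'/E'<27.3$ in case (i) and $\tau h'/E'<61.3$ in case (ii). This proves both parts of the theorem.
\hfill$\square$

\end{document}
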